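\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\SO}{\mathscr{O}}
\newcommand{\SD}{\mathscr{D}}
\newcommand{\SM}{\mathscr{M}}
\newcommand{\SY}{\mathscr{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\textup{log-sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Logarithmic Resolution in Logarithmically Many Weighted Toroidal Blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a reduced, generically toroidal substack of pure codimension in a toroidal stack $Y$ of characteristic zero. Quek resolved $X\subset Y$ by a functorial sequence of weighted toroidal blow-ups, with no bound on its length. We construct a resolution which, for $X\subset\A^n$ defined in degree $d$, has length at most $2(n+1)!\log_2(3(n+2)d)$. In every dimension $n\geq2$, the order of growth $\log d$ is optimal among all sequences of weighted toroidal blow-ups. The resolution is functorial for logarithmically smooth morphisms. It may require one preliminary logarithmic blow-up, which is never needed if the logarithmic structure of $Y$ has rank at most one.
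\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main theorem}

Fix a field $\kk$ of characteristic zero. A \emph{pair} $X\subset Y$ consists of a toroidal Deligne--Mumford stack $Y$ over $\kk$ and a reduced closed substack $X$ of pure codimension $c\geq1$, generically toroidal for the restricted logarithmic structure. A \emph{logarithmically smooth morphism of pairs} is a logarithmically smooth morphism $\widetilde Y\to Y$ with $\widetilde X=X\times_Y\widetilde Y$.

The main theorem of Quek \cite[Theorem 1.1]{Que22} resolves every pair by a functorial sequence of weighted toroidal blow-ups. That sequence ends because an invariant decreases in a well-ordered set, and its length is not estimated. We determine how the number of blow-ups needed grows with the degree of $X$. The word ``prepared'' below is defined in (\ref{prepared}).

\begin{theorem}\label{main}
For every pair $X\subset Y$ there is a logarithmic blow-up $Y_0\to Y$ on which the pullback of the ideal of $X$ is prepared. If the logarithmic structure of $Y$ has rank at most one everywhere, for instance if it is trivial, one can take $Y_0=Y$.

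To each such $Y_0$ is associated a sequence of weighted toroidal blow-ups $\Pi\colon Y_N\to\dots\to Y_0$, with proper transform $X_N\subset Y_N$, such that:
\begin{enumerate}
\item[(a)] $X_N$ and $Y_N$ are toroidal.
\item[(b)] $\Pi$ is an isomorphism away from the preimage of $X\setminus X^{\lsm}$.
\item[(c)] The preimage of $X\setminus X^{\lsm}$ in $X_N$ lies in the toroidal divisor.
\item[(d)] Let $(\widetilde X\subset\widetilde Y)\to(X\subset Y)$ be a logarithmically smooth morphism of pairs, and $\widetilde Y_0\to\widetilde Y$ a logarithmic blow-up which maps to $Y_0$ over $Y$. Then the ideal of $\widetilde X$ is prepared on $\widetilde Y_0$, and its sequence is the pullback of $\Pi$ with trivial blow-ups deleted.
\item[(e)] Suppose $Y=\A^n$, with toroidal divisor a possibly empty union of coordinate hyperplanes. If the ideal of $X$ is generated in degrees $\leq d$, then
\[
N\leq 2\,(n+1)!\,\log_2\bigl(3(n+2)d\bigr).
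\]
\end{enumerate}
\end{theorem}

The same bound holds for principalization (\ref{princ}). For fixed $n$ it is sharp up to a constant factor, even if functoriality is abandoned:

\begin{theorem}\label{lower}
Let $n\geq2$ and $d\geq8$, and give $\A^n$ the trivial logarithmic structure. There is a reduced hypersurface of degree $\leq d$ such that every sequence of weighted toroidal blow-ups of $\A^n$ making its proper transform toroidal has length at least $\log_2d-\log_2\log_2d-2$.
\end{theorem}

\subsection{Comparison with earlier work}

The algorithm of \cite{Que22} combines those of \cite{ATW20a} and \cite{ATW24}. Later versions keep the ambient stack smooth \cite{AQ24,ABQTW25}, or apply to excellent schemes \cite{Tem25,Wlo26}. The general bounds we know for the length of a functorial resolution are those of Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite{BGMW11,BGMW25}. They concern smooth blow-ups, and lie in the Grzegorczyk class $\mathcal E^{n+3}$ in dimension $n$.

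The bound (\ref{main}(e)) needs a new algorithm, since that of \cite{Que22} takes about $\sqrt{2d}$ steps on some plane curves (\S\ref{slow}). As in \cite{Que22}, we never enlarge the ambient space. If re-embedding is allowed, a single toric morphism can suffice \cite{Tev14}.

Two features of \cite[Theorem 1.1]{Que22} are not retained. First, our algorithm has memory: its centers are computed from the original ideal, and need not lie in the proper transform. Second, in rank at least two the choice of $Y_0$ is not canonical, and $Y_0\to Y$ may modify $X^{\lsm}$. By (d), any two choices give the same sequence on a common refinement; compare the modification of the base in \cite{ATW20b}. We do not know whether these two concessions can be avoided, nor do we claim that the factor $(n+1)!$ is optimal.

\subsection{Adapting Jung's method to the functorial setting}

Jung's method (see \cite{PP11}) makes a discriminant monomial and then separates the roots. It depends on a projection. We replace the discriminant by an ideal whose values on arcs, modulo monomials, depend on no choices (\S\ref{sec:disc}). Iterating gives ideals $I=I_1,I_2,\dots,I_n$ of degrees polynomial in $d$, which we principalize in reverse order. Once $I_{m+1}$ is monomial, the zeros of $I_m$ form a tree of clusters with monomial radii. The smallest cluster carrying a prescribed majority of the multiplicity is a toroidal center (\S\ref{sec:tubes}). Blowing it up, and then blowing up a monomial ideal, halves the bound on the multiplicity.

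Several ingredients come from elsewhere. Our centers are Kummer centers as in \cite{ATW20a}, and rescaling derivations by the exceptional ideal follows \cite{ATW20a,ABTW25}. The discriminant is a logarithmic form of the ideal of Chow equations \cite{Kol99}. Its invariance is proved with a mixed version of the multiplicities of \cite{AM93,GG99}. Trees of clusters go back to \cite{KL77}, and the use of valuative balls in all codimensions was suggested by \cite{Hal14}. The lower bound is in the spirit of the resolution complexity of plane curves \cite{LO95}.

\section{Arcs and logarithmic balls}

\subsection{Reminders}\label{reminders}

We use the terminology of \cite{Que22}, and take fiber products in the fs category. Let $Y$ be toroidal of pure dimension $n$, and let $Y^\circ$ be the complement of its toroidal divisor, or \emph{boundary}. A \emph{monomial} is a local section of the logarithmic structure, viewed as a function. We write $\SD^jI$ for the ideal generated by applying logarithmic differential operators of order $\leq j$ to $I$. The ideal $\SM(I)=\bigcup_j\SD^jI$ is the smallest monomial ideal containing $I$ \cite[Theorem 3.4.2]{ATW20a}.

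Logarithmically regular rings are normal, and a function invertible off the boundary is a monomial \cite[Theorems 4.1 and 11.6]{Kat94}. Since factors of an invertible ideal are invertible, we get:

\begin{lemma}\label{factor}
In a logarithmically regular local ring, suppose a product of ideals has the integral closure of a principal monomial ideal. Then each factor is a principal monomial ideal. \qed
\end{lemma}

A toroidal center is determined by its idealistic exponent, a function of valuations $\nu$. Our algorithm uses two kinds of centers.
\begin{enumerate}
\item[(i)] A \emph{monomial center} is locally $\nu(Q)$ for a non-zero monomial ideal $Q$. Its blow-up is a logarithmic blow-up, hence logarithmically \'etale.
\item[(ii)] A \emph{tube of rank $m$} is, \'etale locally along its support,
\[
\min\bigl(\nu(x_1),\dots,\nu(x_m),\nu(q)\bigr),
\]
where the $x_i$ are ordinary parameters and $q$ is zero or a root of a monomial.
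\end{enumerate}
We allow $q=0$ on some connected components of the support and $q\neq0$ on others. Blowing these up separately, as the conventions of \cite{Que22} would require, changes the leading $2$ in (\ref{main}(e)) to $3$.

By the charts in \cite[\S4.4]{Que22}, these blow-ups are toroidal and commute with logarithmically smooth pullback. The exceptional ideal is locally generated by a monomial $e$, and $\nu(e)$ is the exponent of the center. For a tube, $e$ is one of $x_1,\dots,x_m,q$ on each chart. Differentiating $x_i/e$ and $q/e$ shows that $e\partial$ lifts to a logarithmic derivation whenever $\partial$ is one.

\subsection{Logarithmic balls}

An \emph{arc} is a $\kk$-morphism $y\colon\Spec R\to Y$ sending the generic point to $Y^\circ$, where $R=L[[s]]$ and $L$ is algebraically closed. It carries a valuation $\nu_y$, with $\nu_y(s)$ a positive rational number. We freely enlarge $L$ and adjoin roots of $s$. The arc is \emph{dominant} if its image contains a generic point of $Y$. Arcs of a local ring are required to be local homomorphisms. Integral dependence in a noetherian local domain can be tested on injective arcs \cite[\S6.8]{HS06}.

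We call $Y$ a \emph{chart} if it is integral and affine, with a strict \'etale morphism to $\Spec\kk[M]\times\A^{n-r}$, where $M^{\mathrm{gp}}$ has a basis $u_1,\dots,u_r$. The coordinates give a commuting basis $\partial_1,\dots,\partial_n$ of logarithmic derivations. An arc has an injective Taylor homomorphism
\[
\tau_y\colon\SO(Y)\to R[[h_1,\dots,h_n]],\qquad f\mapsto\sum_\alpha(\partial^\alpha f)(y)\,h^\alpha/\alpha!.
\]
We call $R[[h]]$ the \emph{logarithmic ball} of $y$. It is the pullback along $y$ of the completed logarithmic diagonal. So, together with the ideal $(h)$, it is independent of the coordinates, and a logarithmically smooth morphism only adds variables to it. Substituting for $h$ elements of positive valuation produces the \emph{neighbours} of $y$. They are \emph{$\eps$-neighbours} if $\nu(h)\geq\eps$.

We also need an embedded description. Choose functions $z_1,\dots,z_{n'}$ giving a closed embedding $Y\subset\Spec\kk[M]\times\A^{n'}$. The group $\GG=\GG_m^r\times\GG_a^{n'}\subset\A^{r+n'}$ acts on the ambient space, and $Y^\circ\subset\GG$. Put
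\[
\SY_y=\{g\in\GG_R : gy\in Y\}.
\]
This is a base change of the smooth morphism $Y\to[\Spec\kk[M]/\GG_m^r]$, so it is smooth over $R$. Its generic fiber is $y^{-1}Y^\circ$, and its completion at the identity of the closed fiber is $R[[h]]$.

\subsection{Newton functions}

For a non-zero ideal $I$ on a chart and $\eps\geq0$, put
\[
\varphi_I(y,\eps)=\min_j\bigl(\nu_y(\SD^jI)+j\eps\bigr).
\]
This is concave and piecewise linear in $\eps$. Its left and right slopes are the largest and smallest $j$ attaining the minimum. We call $\eps>0$ a \emph{break} if they differ.

The number $\varphi_I(y,\eps)$ is the Gauss valuation of $\tau_y(I)$ with $\nu(h_i)=\eps$. Hence
\begin{equation}\label{gauss}
\varphi_{IJ}=\varphi_I+\varphi_J.
\end{equation}
For rational $\eps>0$ it is also the minimum of $\nu_{y'}(I)$ over dominant $\eps$-neighbours $y'$. The infimum over all dominant neighbours is $\varphi_I(y,0)=\nu_y(\SM(I))$.

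\begin{definition}
The \emph{clean part} of $I$ is the function $\Phi_I(y)=\nu_y(I)-\nu_y(\SM(I))$ on dominant arcs. We also put $\Phi_I(y,\eps)=\varphi_I(y,\eps)-\varphi_I(y,0)$.
\end{definition}

By the preceding description, the clean part determines $\Phi_I(y,\eps)$. Both functions commute with logarithmically smooth pullback.

\section{Discriminant ideals}\label{sec:disc}

\subsection{Construction}\label{construction}

Let $I,J$ be non-zero ideals on a chart, and let $m\geq1$. Put $I^+=\sum_jt^j\SD^jI\cdot\SO(Y)[t]$. Fix generators $f$ of $I$, and $j_0\geq1$ with $\SD^{j_0}I=\SM(I)$. Then $I^+$ is generated by the $t^j\partial^\alpha f$ with $|\alpha|\leq j\leq j_0$. A \emph{generic element} is a linear combination of these generators with new indeterminates as coefficients. Do the same for $J$.

Take generic elements $a_1,\dots,a_m$ of $I^+$ and $b,b'$ of $J^+$, and let $\lambda$ denote all their coefficients. The leading coefficient of $b$ in $t$ is a generic element of $\SM(J)$. Over the open subset of $Y^\circ_{\kk(\lambda)}$ where it is invertible, put
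\[
W=\text{the closure of }V(a_1,\dots,a_m,b)\setminus V(t).
\]
This is finite over that open subset. The linear systems have no base points where $t\neq0$, so $W$ is empty or of pure dimension $n-m$. Push the divisor of $tb'$ on $W$ forward, and let $T$ be the closure of the resulting cycle in $\A^{r+n'}_{\kk(\lambda)}$.

If $T=0$, in particular if $m\geq n$, put $G=1$. Otherwise $T$ has dimension $n-m-1$, and its Chow form $\mathrm{Ch}_T$ is a polynomial in $n-m$ affine-linear forms. Scale it to have coefficients in $\kk[\lambda]$. With new indeterminates $v$, put
\[
G(y)=\mathrm{Ch}_T(\ell_1,\dots,\ell_{n-m}),\qquad
\ell_i=\sum_jv_{ij}\Bigl(\frac{u_j}{u_j(y)}-1\Bigr)+\sum_jv'_{ij}\bigl(z_j-z_j(y)\bigr).
\]
As a function of $y$, this is an element of $\SO(Y^\circ)[\lambda,v]$.

\begin{definition}
The \emph{discriminant} $\Delta=\Delta_m(I,J)$ is the ideal generated by the coefficients of $G$, multiplied by a common monomial to make them regular on $Y$.
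\end{definition}

All the $\ell_i$ vanish at $y$, so $G$ vanishes on $T$. Spreading out gives:

\begin{lemma}\label{vanish}
For $\lambda$ in a dense open set and all $v$, the specialization of $G$ vanishes on the image of $W\cap V(tb')$, formed with the specialized $a_i,b,b'$. \qed
\end{lemma}

Now fix an arc $y$, and let $R'$ be the localization of $R[\lambda,v]$ at $(s)$. After translating by $y^{-1}$, the $\ell_i$ define a generic projection $\ell\colon\A^{r+n'}_{R'}\to\A^{n-m}_{R'}$ sending the identity to $0$. Let $\overline T$ be the closure of $y^{-1}T$ over $R'$. The closed fiber of its projective closure has dimension $n-m-1$. Therefore $\ell$ is finite on $\overline T$, and no point of the closed fiber of $\overline T$ other than the identity maps to $0$. On the generic fiber, $\ell_*\overline T$ is the divisor of the non-zero polynomial
\[
P_y(\xi)=\mathrm{Ch}_T(\ell_1-\xi_1,\dots,\ell_{n-m}-\xi_{n-m}).
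\]
The series $\tau_y(G)$ is obtained from $P_y\circ\ell$ by multiplying the $v_{ij}$ by units. So, up to a constant factor, $\tau_y(\Delta)$ is generated by the coefficients of $P_y\circ\ell$ with respect to $(\lambda,v)$. In particular $\Delta\neq0$.

\subsection{Leading forms}

Let $y$ be an arc and $0\neq\varrho\in R$. Given a non-zero ideal on $Y$, apply $\tau_y$, replace $h$ by $\varrho h$, divide the ideal by the largest possible power of $s$, and reduce modulo $s$. The result is a non-zero ideal of $L[[h]]$, say of order $\omega$. We call the degree $\omega$ parts of its elements the \emph{leading forms}.

\begin{lemma}\label{codim}
For all $y$ and $\varrho$, the common zero set of the leading forms of $\Delta_m(I,J)$ is empty or has codimension at least $m+1$ in $\A^n_L$.
\end{lemma}

\begin{proof}
Let $Z$ be a component of that zero set. Let $f\neq0$ be the leading form of $P_y\circ\ell$, over $L(\lambda,v)$. Its coefficients with respect to $(\lambda,v)$ are leading forms of $\Delta$, so $f$ vanishes on $Z$.

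The restriction of $\ell$ to $\SY_y$ is smooth at the identity, and the kernel $V$ of its differential is a generic subspace of dimension $m$. Each vector of $V$ is the value at the closed point of an $R'$-derivation of $R'[[h]]$ killing $\ell$, hence killing $P_y\circ\ell$. Taking lowest terms shows that $f$ is invariant under translation by $V$. So $f$ vanishes on $Z+V$, which has dimension $\min(n,\dim Z+m)$ because $V$ is generic over $L$. Hence $\dim Z+m\leq n-1$.
\end{proof}

\subsection{The clean part of the discriminant is well-defined}

\begin{proposition}\label{invariance}
The function $\Phi_\Delta$ depends only on $m$, $\Phi_I$ and $\Phi_J$. Its formation commutes with logarithmically smooth morphisms.
\end{proposition}

\begin{proof}
Fix a dominant arc $y$ with $\nu(s)=1$. Let $\fa,\fb\subset R[[h,t]]$ be $\tau_y(I^+)$ and $\tau_y(J^+)$, each divided by the largest possible power of $s$. Both contain a power of $t$. An injective arc of $R[[h,t]]$ gives a neighbour $y'$, and its value on $\fa$ is $\Phi_I(y',\nu(t))$. So $\Phi_I$ and $\Phi_J$ determine the integral closures of $\fa$ and $\fb$. Below we adjoin indeterminates to the residue field, and complete, without changing notation.

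\emph{Step 1: an intrinsic number.} For $m\leq n$, let $S$ be the quotient of $R[[h,t]]$ by $n-m$ generic elements $\ell_i$ of $(h)$. It is regular of dimension $m+2$. Let $B\to\Spec S$ be the normalized blow-up of $\fa\fb$, with line bundles $L_1=\fa\SO_B$ and $L_2=\fb\SO_B$. Put
\[
\chi(y)=\sum_E\ord_E(t\fb)\,(L_1^m\cdot L_2\cdot E),
\]
where $E$ runs over the prime divisors lying over the closed point.

This depends only on the integral closures of $\fa$ and $\fb$. It is also independent of the generators of $(h)$. Indeed, adding a generator $\sum_jf_jh_j$ with coefficient $v'_i$ in $\ell_i$ amounts to the automorphism $v_{ij}\mapsto v_{ij}+v_i'f_j$, which fixes $\fa$, $\fb$ and $t$.

The generic sections $a_1,\dots,a_m$ of $L_1$ and $b$ of $L_2$ cut out a curve in $B$. By Bertini's theorem, it meets the closed fiber only at general points of the divisors $E$, transversally, and $b'$ generates $L_2$ at these points. It maps birationally onto the closure $\Gamma$ of $V(a_1,\dots,a_m,b)\setminus V(t)$ in $\Spec S$. Writing $e(-;-)$ for Hilbert--Samuel multiplicity, we get $\chi(y)=e(tb';\Gamma)$.

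\emph{Step 2: comparison with $G$.} Let $m<n$, and let $\overline W$ be the closure of $V(a_1,\dots,a_m,b)\setminus V(t)$ in $\Spec R[[h,t]]$. Since there are no base points where $t\neq0$, it has pure dimension $n-m+1$ (if non-empty) and no component inside $V(s)$. So it is the germ of the closure of $y^{-1}W$.

On $\overline W\cap V(tb')$, the ideal $(h)$ vanishes only at the closed point. For $s\neq0$ this holds because $y$ is dominant, hence not in $T$. For $s=0$ it holds because $b$ is a unit times a monic polynomial in $t$. Thus $(tb',\ell)$ is a system of parameters on $\overline W$, and $\overline W\cap V(\ell)$ equals $\Gamma$ as a cycle. The associativity formula for multiplicities gives
\[
\chi(y)=e\bigl((tb',\ell);\overline W\bigr)=e\bigl(\ell;\operatorname{div}_{\overline W}(tb')\bigr).
\]

Split this divisor into the components inside $V(s)$ and the rest. The former contribute the same amount for $y$ and for any dominant neighbour $y'$ defined over $R$. Indeed, translation identifies their logarithmic balls, and the two ideals $(h)$ agree modulo $s$.

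The remaining components push forward to the germ of $\overline T$ at the identity. Here we use that $a_1$ and $b$ have no common zero with $t\neq0$ on the line above the identity of the closed fiber. By the projection formula \cite[\S4.3]{Ful98} for the finite map $\ell$, they contribute $\nu(P_y(0))-\nu(P_y)$, where $\nu(P_y)$ is the Gauss valuation. The latter is unchanged on passing to $y'$, since translation by $\GG(R)$ acts on linear forms by a matrix invertible over $R$. As $P_y(0)=G(y)$, we obtain
\[
\nu_y(\Delta)-\nu_{y'}(\Delta)=\chi(y)-\chi(y').
\]
Now $\Phi_\Delta(y)$ is the supremum of the left side over dominant neighbours, with $R$ enlarged as needed. This proves the first assertion.

\emph{Step 3: functoriality.} A logarithmically smooth morphism replaces $R[[h]]$ by $R[[h,h']]$ and extends $\fa$ and $\fb$. If $m\leq n$, eliminate $h'$ using the additional generic linear forms. This recovers $S$, so $\chi$ is unchanged, which settles the case $m<n$. If $m=n$, then $S=R[[h,t]]$, so $\chi$ is constant on neighbours. If $m>n$, the ring $S$ upstairs is a power series ring over $R[[h,t]]$ in at least one variable, so there are no divisors $E$ and $\chi=0$. In these last two cases the clean part is zero both upstairs and downstairs.
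\end{proof}

\subsection{The tower associated to an ideal}

For a non-zero ideal $I$ on a chart, put
\[
I_1=I,\qquad J_m=I_1\cdots I_m,\qquad I_{m+1}=\Delta_m(I_m,J_m),
\]
and $J_0=(1)$. Note that $I_m=(1)$ for $m>n$. By (\ref{invariance}) and \eqref{gauss}, the functions
\[
\Phi_m=\Phi_{I_m},\qquad\Psi_m=\Phi_{J_m}=\Phi_1+\dots+\Phi_m
\]
are independent of all choices. They are therefore defined for a nowhere zero ideal on any toroidal stack, and commute with logarithmically smooth pullback.

\begin{lemma}\label{degree}
Let $Y=\A^n$ be as in \textup{(\ref{main}(e))}, let $I$ be generated in degrees $\leq d$, and put $C=3(n+2)$. Then every slope of $\Phi_m(y,\cdot)$ is at most $C^{-1}(Cd)^{(m+1)!/2}$.
\end{lemma}

\begin{proof}
Suppose $I_m$ and $J_m$ are generated in degrees $\leq d_m$, starting with $d_1=d$. The operators $u^\alpha\partial_u^\alpha\partial_z^\beta$ of order greater than $d_m$ kill the generators. So we may take $j_0=d_m$, and the slopes of $\Phi_m$ are at most $d_m$.

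The polynomials $a_i$, $b$ and $tb'$ have degree at most $3d_m$. By B\'ezout's inequality \cite[\S8.4]{Ful98}, $\deg T\leq(3d_m)^{m+2}$. The Chow form has degree $\deg T$ in the maximal minors of the matrix of linear forms. Each minor of our matrix becomes a polynomial of degree $\leq n+1$ in $y$ after multiplication by $u_1(y)\cdots u_r(y)$. So $I_{m+1}$ can be generated in degrees $\leq(n+1)\deg T$, and we may take $d_{m+1}=(n+2)(3d_m)^{m+2}$. Then $Cd_{m+1}\leq(Cd_m)^{m+2}$, and the lemma follows by induction.
\end{proof}

\begin{definition}\label{prepared}
Given a chart with a tower as above, the logarithmic blow-up along $\SM(J_n)$, equipped with the pullback of $I$, is called a \emph{standard model}. An ideal on a toroidal stack is \emph{prepared} if, \'etale locally, it is a logarithmically smooth pullback of a standard model.
\end{definition}

\begin{lemma}\label{preparation}
Logarithmically smooth pullbacks of prepared ideals are prepared. Every nowhere zero ideal becomes prepared after a logarithmic blow-up. If the logarithmic structure has rank at most one, it is already prepared.
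\end{lemma}

\begin{proof}
The first assertion is clear. The last holds because in rank at most one non-zero monomial ideals are invertible.

For the second, cover the stack by finitely many charts. We must make finitely many monomial ideals on these charts invertible. After a logarithmic blow-up, the stack is smooth with simple normal crossing boundary \cite[Theorem 6.5.1]{Wlo20}. Each of our ideals is then locally generated by monomials in the boundary components, so it locally agrees with a global monomial ideal. Finitely many global ideals suffice, and we blow up their product. A composition of logarithmic blow-ups is again one \cite[\S4]{Niz06}.
\end{proof}

\section{Majority tubes}\label{sec:tubes}

Fix a tower on a chart $Y$ and an integer $1\leq m\leq n$. In this section $I$, $J$ and $\Delta$ stand for $I_m$, $J_m$ and $I_{m+1}$, and $\kappa$ is the algebraic closure of $\kk$.

\subsection{Local models}

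\begin{definition}
A \emph{local model} consists of:
\begin{enumerate}
\item[(i)] a complete toroidal local $\kappa$-algebra $(O,\fm)$ with residue field $\kappa$, and a logarithmic morphism $\Spec O\to Y$;
\item[(ii)] a monomial $\rho\in O$, and extensions of the $\partial_i$ to commuting derivations of $O[1/\rho]$ such that each $\rho\partial_i$ is a continuous logarithmic $\kappa$-derivation of $O$.
\end{enumerate}
We require $\SM(J)O$, $\Delta O$ and $\sum_j\rho^j\SD^jJ\cdot O$ to be principal monomial ideals.
\end{definition}

Let $\mu'$ generate the last ideal. By \eqref{gauss} and (\ref{factor}), $\sum_j\rho^j\SD^jI\cdot O$ is also generated by a monomial $\mu$. Put
\[
F=\sum_iO\rho\partial_i,\qquad
\fa_j=\mu^{-1}\sum_{i\leq j}\rho^i\SD^iI\cdot O,\qquad
\fb_j=\mu'^{-1}\sum_{i\leq j}\rho^i\SD^iJ\cdot O.
\]
Since $F$ preserves monomial ideals, $\fa_{j+1}=\fa_j+F(\fa_j)$, and likewise for $\fb_j$. The \emph{order} $\omega$ of the model is the least $j$ with $\fa_j=O$. For an arc $y$ of $O$, put
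\[
\varphi_\fa(y,\eps)=\min_j\bigl(\nu_y(\fa_j)+j\eps\bigr)=\varphi_I\bigl(y,\nu_y(\rho)+\eps\bigr)-\nu_y(\mu),
\]
and define $\varphi_\fb$ in the same way. The right slope of $\varphi_\fa(y,\cdot)$ at $0$ is $\omega$. By \eqref{gauss}, every break of $\varphi_\fa$ is a break of $\varphi_\fb$.

Elements $x_1,\dots,x_m\in\fm$ are \emph{transversal} if the matrix $(\rho\partial_ix_j)$ has rank $m$ modulo $\fm$. They are then part of a system of ordinary parameters. We write $\nu(x)$ for $\min_i\nu(x_i)$.

\begin{lemma}[Splitting]\label{split}
Assume $\omega\geq1$. We can write $O=A[[x_1,\dots,x_m]]$, where $A$ is toroidal and contains all monomials up to units, so that:
\begin{enumerate}
\item[(i)] $x_i\in\fa_{\omega-1}$ and $\partial/\partial x_i\in F$;
\item[(ii)] the image of $\fa_0$ in $\kappa[[x]]$ has order $\omega$, and its forms of degree $\omega$ have no common zero in $\PP^{m-1}$.
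\end{enumerate}
\end{lemma}

\begin{proof}
For any arc $y$ of $O$ and $\varrho=\rho(y)$, the leading forms of $I$ are spanned by
\[
\sum_{|\alpha|=\omega}\bigl(\rho^\omega\partial^\alpha f/\mu\bmod\fm\bigr)\,h^\alpha/\alpha!,\qquad f\in I.
\]
Their zero set has codimension at least $m$, by (\ref{codim}) if $m>1$ and trivially if $m=1$. After a general linear change of the $\partial_i$, their restrictions to $h_{m+1}=\dots=h_n=0$ have no non-trivial common zero. In characteristic zero, the derivatives of order $\omega-1$ of these restrictions then span all linear forms in $h_1,\dots,h_m$. Hence there are $x_1,\dots,x_m\in\fa_{\omega-1}$ with $(\rho\partial_ix_j)_{i,j\leq m}$ invertible.

The module spanned by $\rho\partial_1,\dots,\rho\partial_m$ is closed under brackets. So its basis $\delta_1,\dots,\delta_m$ dual to the $x_j$ commutes. The ring homomorphism $\sum_\alpha(-x)^\alpha\delta^\alpha/\alpha!$ retracts $O$ onto $A=\bigcap\ker\delta_i$, has kernel $(x)$, and multiplies monomials by units. Taylor's formula gives $O=A[[x]]$ with $\delta_i=\partial/\partial x_i$. The forms in (ii) are the restricted leading forms, up to a linear change of variables.
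\end{proof}

Fix such a splitting, and let $\fa_j^\circ,\fb_j^\circ$ be the images of $\fa_j,\fb_j$ in $A=O/(x)$. We view an arc $w$ of $A$ as the arc of $O$ with $x=0$. For $f\in\fa_j$, the coefficient of $x^\alpha$ in $f$ lies in $\fa^\circ_{j+|\alpha|}$, and likewise for $\fb_j$. Apply Taylor's formula in both directions. If $w$ is the restriction to $A$ of an arc $y$, we find
\begin{equation}\label{lip}
\varphi_\fa(y,\eps)=\varphi_\fa(w,\eps)\quad\text{and}\quad\varphi_\fb(y,\eps)=\varphi_\fb(w,\eps)\qquad\text{for }\eps\leq\nu_y(x).
\end{equation}
Moreover $\varphi_\fa(w,\eps)=\omega\eps$ up to its first break
\[
\eps_1(w)=\min_{j<\omega}\frac{\nu_w(\fa_j^\circ)}{\omega-j}\in(0,\infty].
\]

\subsection{The first edge is monomial}

This is where the hypothesis on $\Delta$ is used.

\begin{proposition}\label{edge}
Assume $\omega\geq1$. After adjoining roots of monomials to $A$, the following hold for all arcs $w$ of $A$.
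\begin{enumerate}
\item[(i)] $\eps_1(w)=\nu_w(q)$ for a fixed $q\in A$ which is zero or a non-unit monomial. Moreover $\fa_j\subset(x,q)^{\omega-j}$ for $j\leq\omega$.
\item[(ii)] For $\eps\leq\eps_1(w)$, the number $\varphi_\fb(w,\eps)$ depends only on $\eps$ and the values of $\nu_w$ on monomials. If $q\neq0$, then $\varphi_\fb(w,\eps_1(w))$ is the value of a fixed monomial.
\end{enumerate}
\end{proposition}

\begin{proof}
Substitute $\rho t$ for $t$ in \S\ref{construction}, and divide by $\mu$ or $\mu'$. Then the $a_i$ become generic elements of $\fa=\sum t^j\fa_j$, and $b,b'$ become generic elements of $\fb=\sum t^j\fb_j$. Let $\kappa_1$ be the algebraic closure of the field generated over $\kappa$ by the coefficients of the $a_i$ and $b$. Put $A_1=A\widehat\otimes_\kappa\kappa_1$. We extend each arc $w$ to $A_1$ so that these coefficients remain algebraically independent over the residue field of $w$.

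\emph{Step 1: a finite cover.} Let $Z=V(a_1,\dots,a_m,b)\subset\Spec A_1[[x,t]]$. By (\ref{split}(ii)), $(a_1,\dots,a_m,t)$ is a system of parameters of the closed fiber $\kappa_1[[x,t]]$. Since $\fb$ contains a power of $t$, the same is true of $(a_1,\dots,a_m,b)$. So $Z$ is finite and flat over $A_1$.

Let $C$ be the normalized coordinate ring of a component of $Z$ not contained in $V(t)$. It is a local domain, and a finite extension of $A_1$. Specialize $v$ and the coefficients of $b'$ to general values in $\kappa_1$. Since $\Delta O$ and $\SM(J)O$ are principal monomial, $G$ and the leading coefficient of $b$ are invertible off the boundary. There $\Spec C$ maps into $W$. By (\ref{vanish}), $tb'$ is therefore invertible on $\Spec C$ off the boundary. This has two consequences.

First, the norm of $t$ from $C$ to $A_1$ is a monomial. Second, $\fb C=(b')$ by normality, since the general element $b'$ has the same order as $\fb$ along each of the finitely many boundary divisors. By \eqref{gauss}, $\fb C$ has the integral closure of a product with $\fa C$ as a factor. So $\fa C$ is principal too.

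\emph{Step 2: points of the cover detect breaks.} A \emph{point over $w$} is a zero $(x,t)$ of $a_1,\dots,a_m,b$ extending $w$, with $\nu(x),\nu(t)>0$ and $t\neq0$. Let $0<\eps\leq\eps_1(w)$ be rational. We claim:
\begin{quote}
$(\ast)$ there is a point over $w$ with $\nu(t)=\eps\leq\nu(x)$ if and only if $\eps$ is a break of $\varphi_\fb(w,\cdot)$.
\end{quote}
Choose $e$ with $\nu(e)=\eps$, and substitute $x=e\bar x$ and $t=e\bar t$. Divide $\fa$ by $e^\omega$ and $\fb$ by an element of value $\varphi_\fb(w,\eps)$, and reduce to the residue field. Elements of $O[[t]]$ reduce to constants. So we get finite-dimensional linear systems $\bar\fa,\bar\fb$ of polynomials in $(\bar x,\bar t)$, and $a_i,b$ reduce to generic members.

The system $\bar\fa$ contains $\bar t^\omega$ and the $\bar t^{\omega-1}\bar x_i$. It is homogeneous if $\eps<\eps_1(w)$. Let $j_+\geq j_-$ be the left and right slopes of $\varphi_\fb(w,\cdot)$ at $\eps$. All terms occurring in $\bar\fb$ have degree between $j_-$ and $j_+$. The system $\bar\fb$ contains $\bar t^{j_+}$, and a polynomial $f$ in which $\bar t^{j_-}$ occurs.

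If $\eps$ is not a break, then $\eps<\eps_1(w)$, and both systems are homogeneous. They have no base points on the open set $\bar t\neq0$ of $\PP^m$. So $m+1$ generic members have no common zero there, and no point as in $(\ast)$ exists.

If $\eps$ is a break, the $m+1$ functions $\bar x_i/\bar t$ and $f/\bar t^{j_+}$ are algebraically independent. So some $m$ members of $\bar\fa$ and one member of $\bar\fb$ meet transversally at a point with $\bar t\neq0$. The same then holds for generic members, and Hensel's lemma lifts the common zero. This proves $(\ast)$.

\emph{Step 3: conclusion.} Call $C$ \emph{upper} if $\fa C=(t^\omega)$. Every point over $w$ lifts to some $C$. As $\fa C$ is principal and $C$ is local, $C$ is upper if and only if $\nu(\fa)=\omega\nu(t)$ at that point. By (\ref{split}(i)) and \eqref{lip}, this says exactly that $\nu(t)\leq\min(\nu(x),\eps_1(w))$.

For upper $C$, let $j(C)$ be the largest $j$ with $t^j\fb_jC=\fb C$. Since $\fb C$ is principal, at every point of $C$ this is the largest $j$ minimizing $\nu(\fb_j)+j\nu(t)$. By \eqref{lip} it is the left slope of $\varphi_\fb(w,\cdot)$ at $\nu(t)$. By $(\ast)$, $\nu(t)$ is a break, and a break is determined by its left slope. So all points of $C$ over $w$ have the same $\nu(t)$. This value is $\nu_w(q_C)$, where $q_C$ is the $[C:A_1]$-th root of a monomial of $A$ equal to the norm of $t$ up to a unit.

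Thus, for every $w$, the breaks of $\varphi_\fb(w,\cdot)$ in $(0,\eps_1(w)]$ are exactly the numbers $\nu_w(q_C)$ for upper $C$, with left slopes $j(C)$. Adjoin the $q_C$ to $A$.

Suppose $\fa_j^\circ\neq0$ for some $j<\omega$. For injective $w$, the number $\eps_1(w)$ is finite and is the last of these breaks. It therefore equals $\nu_w(q)$, where $q=q_C$ with $j(C)$ minimal. So $\sum_{j<\omega}(\fa_j^\circ)^{\omega!/(\omega-j)}$ has the integral closure of $(q^{\omega!})$. This gives $\eps_1(w)=\nu_w(q)$ for all $w$, and $\fa_j^\circ\subset(q^{\omega-j})$ by normality. Part (i) follows by Taylor expansion. Part (ii) follows from the list of breaks and slopes, since $\varphi_\fb(w,0)=0$.

Otherwise, take $q=0$. It only remains to see that the slope after the last break is independent of $w$. For injective $w$ it is the least $j$ with $\fb_j^\circ\neq0$. The list of breaks and slopes shows that this ideal takes the values of a monomial on injective arcs. So it is principal monomial, and no arc kills it. Hence the slope is $j$ for every $w$.
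\end{proof}

\subsection{Following the majority}

Fix an integer $\theta\geq1$. Let $\eta(y)\in[0,\infty]$ be the least $\eps$ at which the right slope of $\varphi_\fa(y,\cdot)$ is less than $\theta$.

\begin{proposition}\label{tube}
Assume $\theta\leq\omega<2\theta$. There are transversal elements $z_1,\dots,z_m\in O$, and an element $q_*$ which is zero or a root of a non-unit monomial, such that for all arcs $y$ of $O$:
\begin{enumerate}
\item[(i)] $\eta(y)=\min(\nu_y(z),\nu_y(q_*))$;
\item[(ii)] for $\eps\leq\eta(y)$, the number $\varphi_\fb(y,\eps)$ depends only on $\eps$ and the values of $\nu_y$ on monomials.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\omega$. Until the last paragraph we adjoin roots of monomials to $A$ as needed. Take $x$ and $q$ as in (\ref{split}) and (\ref{edge}), and put $\eps_0=\min(\nu_y(x),\nu_y(q))$. By \eqref{lip}, $\varphi_\fa(y,\eps)=\omega\eps$ on $[0,\eps_0]$, and (ii) holds on this interval.

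If $q=0$, then (\ref{split}(ii)) and (\ref{edge}(i)) give $\nu_y(\fa_0)=\omega\nu_y(x)$. So we take $z=x$ and $q_*=0$.

Assume $q\neq0$. The right slope at $\eps_0$ is less than $\omega$. If $\nu_y(x)\leq\nu_y(q)$, this follows from $x_i\in\fa_{\omega-1}$. Otherwise it follows from \eqref{lip}.

To compute this slope, identify $(x,q)^i/\fm(x,q)^i$ with the forms of degree $i$ in $\kappa[\bar x,\bar q]$. Let $\Lambda$ be the image of $\fa_0$ in degree $\omega$. A derivation $\delta\in F$ lowers the degree by one, acting as $\sum_i(\delta x_i\bmod\fm)\,\partial/\partial\bar x_i$. So the image of $\fa_j$ in degree $\omega-j$ is spanned by the $j$-th $\bar x$-derivatives of $\Lambda$. The right slope at $\eps_0$ is the least $j$ for which one of them is non-zero at the reduction of $[x(y):q(y)]$ in $\PP^m$.

On the hyperplane $\bar q=0$ the slope is $0$, by (\ref{split}(ii)). Elsewhere it is the multiplicity of $\Lambda$ at the point. There is at most one point of multiplicity $\geq\theta$, over any extension of $\kappa$. Indeed, since $2\theta>\omega$, the line through two such points would lie in the base locus of $\Lambda$, and it would meet $\bar q=0$. If there is no such point, then $\eta=\eps_0$, and we take $z=x$ and $q_*=q$.

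Otherwise the point is $[\zeta:1]$ with $\zeta\in\kappa^m$. Put
\[
O_1=A[[x']],\qquad x=q(\zeta+x'),\qquad\rho_1=\rho q.
\]
A logarithmic derivation of $O$ killing $x$ extends to a logarithmic derivation of $O_1$. Hence, for $\delta\in F$,
\begin{equation}\label{rescale}
q\delta=\sum_i\delta(x_i)\,\partial/\partial x_i'+q\cdot(\text{a logarithmic derivation of }O_1).
\end{equation}
By (\ref{edge}(ii)), \eqref{lip} and (\ref{factor}), the ideal $\sum_j\rho_1^j\SD^jJ\cdot O_1$ is principal monomial. So $(O_1,\rho_1)$ is a local model. Its order is the multiplicity of $\Lambda$ at $[\zeta:1]$, which is at least $\theta$ and less than $\omega$.

Let $z'$ and $q_*'$ be given by induction. By \eqref{rescale}, the matrix $\partial z'/\partial x'$ is invertible. So $(z')=(x'-\sigma')$ with $\sigma'\in\fm_A^{\oplus m}$. Put
\[
\sigma=q(\zeta+\sigma'),\qquad z=x-\sigma,\qquad q_*=qq_*'.
\]
The $z_i$ are transversal because $q$ divides $\sigma$. If $\nu_y(x-q\zeta)>\nu_y(q)$, then $y$ factors through $O_1$, and
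\[
\eta(y)=\nu_y(q)+\min\bigl(\nu_y(z'),\nu_y(q_*')\bigr)=\min\bigl(\nu_y(z),\nu_y(q_*)\bigr).
\]
If not, then $\eta(y)=\eps_0=\nu_y(x-q\zeta)=\nu_y(z)<\nu_y(q_*)$. This proves (i). Part (ii) holds for $\eps\leq\nu_y(q)$ as noted above. If $\nu_y(q)<\eps\leq\eta(y)$, then $y$ factors through $O_1$, and (ii) holds by induction.

Finally we descend $z$ to the original ring. Let $g$ belong to the Galois group of the roots adjoined. The function $\eta$ is $g$-invariant, so $\nu_y(gz)\geq\eta(y)$. Taking arcs with $x=\sigma$ gives $\nu(g\sigma-\sigma)\geq\nu(q_*)$ on all arcs of $A$. By normality, $q_*$ divides $g\sigma-\sigma$. So replacing $\sigma$ by its average preserves the ideal $(z,q_*)$ and transversality.
\end{proof}

\section{Logarithmic principalization}

\subsection{Statement of theorem}

Let $I$ be a prepared ideal on a toroidal stack $Y_0$. For a dominant arc $y$, let $\gamma_{m,\theta}(y)$ be the least $\eps\geq0$ at which the right slope of $\Phi_m(y,\cdot)$ is less than $\theta$. On a chart, for any large $j_0$,
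\begin{equation}\label{gamma}
\gamma_{m,\theta}(y)=\min_{i<\theta}\ \max_{\theta\leq j\leq j_0}\frac{\nu_y(\SD^iI_m)-\nu_y(\SD^jI_m)}{j-i}.
\end{equation}

The algorithm carries an invertible monomial ideal $\rho$, initially $(1)$. For $m=n,n-1,\dots,1$, and for each $m$ with $\theta$ descending through the powers of two $\dots,4,2,1$, it performs the following \emph{step $(m,\theta)$}.
\begin{enumerate}
\item[(A)] Blow up the center $\eta(y)=\max\bigl(0,\gamma_{m,\theta}(y)-\nu_y(\rho)\bigr)$, and multiply $\rho$ by the exceptional ideal.
\item[(B)] Blow up the center $\Psi_m(y,\nu_y(\rho))$, using the new $\rho$.
\end{enumerate}

\begin{theorem}[Logarithmic Principalization]\label{princ}
In each step, \textup{(A)} is the blow-up along a tube of rank $m$, and \textup{(B)} is the blow-up along a monomial center. Both are trivial if $\theta$ exceeds all slopes of $\Phi_m$. At the end, the pullback of $I$ is an invertible monomial ideal.

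Up to trivial blow-ups, the sequence commutes with logarithmically smooth pullback. If $I$ is a logarithmically smooth pullback of an ideal as in \textup{(\ref{degree})}, there are at most $2(n+1)!\log_2(3(n+2)d)$ non-trivial blow-ups.
\end{theorem}

\subsection{Proof of logarithmic principalization}

\begin{proof}[Proof of \textup{(\ref{princ})}]
The centers are expressed through the $\Phi_m$, which commute with logarithmically smooth pullback and vanish for $m>n$. By \S\ref{reminders}, it suffices to treat a standard model; gluing and functoriality then follow. On a standard model every $\SM(J_m)$ is invertible, by \eqref{gauss} and (\ref{factor}).

We show that the current stack $Y'$ satisfies the following before step $(m,\theta)$:
\begin{enumerate}
\item[(i)] the $\rho\partial_i$ are logarithmic derivations;
\item[(ii)] $I_{m+1}\SO_{Y'}$ and $\sum_j\rho^j\SD^jJ_m\cdot\SO_{Y'}$ are invertible monomial ideals;
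\item[(iii)] $\nu_y(\rho)\geq\gamma_{m,2\theta}(y)$ for all dominant arcs $y$.
\end{enumerate}
Initially (i) and (ii) hold. For each $m$, condition (iii) holds for large $\theta$. If $\theta$ exceeds all slopes of $\Phi_m$, then $\eta=0$, and (B) is trivial by (ii).

\emph{The center in \textup{(A)} is a tube.} Work on an \'etale cover of $Y'$, after extending scalars to $\kappa$. The completion $O$ at a closed point $p$ is a local model. Its order $\omega$ is less than $2\theta$ by (iii), and $\eta$ is the function of (\ref{tube}). By \eqref{gamma}, $\eta$ is given by a $\mathbb Q$-Cartier divisor $E$ on some normal modification $\pi\colon B\to Y'$. Two functions of this kind which agree on dominant arcs centered at $p$ agree over a neighbourhood of $p$, by properness. In particular, $\eta=0$ near $p$ if $\omega<\theta$.

If $\omega\geq\theta$, take $z$ and $q_*$ from (\ref{tube}), and put $\mathscr K=\pi_*\SO_B(-\lceil E\rceil)$. The morphism $\Spec O\to Y'$ is regular, so $B\times_{Y'}\Spec O$ is normal and the pullback of $\lceil E\rceil$ is the round-up of the pullback of $E$. Since $\nu(z)\geq\eta$, flat base change gives $z_i\in\mathscr KO\subset\fm$. Choose $\widetilde z_i\in\mathscr K_p$ congruent to $z_i$ modulo $\fm\mathscr KO$. The $\widetilde z_i$ are transversal, and $\nu(\widetilde z-z)>\eta$ on dominant arcs centered at $p$. Thus $\eta=\min(\nu(\widetilde z),\nu(q_*))$ at $p$, hence near $p$.

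\emph{The center in \textup{(B)} is monomial.} Let $Y''\to Y'$ be the blow-up (A), with exceptional monomial $e$. The center in (B) is given by the ideal
\[
\mathscr Q=\SM(J_m)^{-1}\sum_j(\rho e)^j\SD^jJ_m\cdot\SO_{Y''},
\]
where $\rho$ still denotes the old ideal. Away from $e=0$, it is invertible monomial by (ii).

Consider dominant arcs centered at a closed point where $e=0$. Apply (\ref{tube}(ii)) with $\eps=\eta(y)=\nu_y(e)$. It shows that $\nu_y(\mathscr Q)$ depends only on the values of $\nu_y$ on monomials. Replace $\nu_y$ by the monomial valuation which has these same values and gives weight $\delta>0$ to a system of ordinary parameters. Letting $\delta\to0$ gives $\nu_y(\mathscr Q)=\nu_y(\SM(\mathscr Q))$. So the center is monomial, and $\mathscr Q$ becomes invertible monomial after (B), by (\ref{factor}).

\emph{The conditions persist.} Condition (i) persists by \S\ref{reminders}, and we have just restored (ii). The new $\rho$ satisfies $\nu_y(\rho)\geq\gamma_{m,\theta}(y)$, which is (iii) for $\theta/2$. After step $(m,1)$ every local model has order $0$, so $I_m$ pulls back to an invertible monomial ideal. Together with \eqref{gauss} and (\ref{factor}), this gives (ii) for $m-1$. For $m=1$ it gives principalization.

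\emph{The count.} By (\ref{degree}), at most $\frac12(m+1)!\log_2(Cd)$ values of $\theta$ give a non-trivial step for a given $m$. Each step has two blow-ups, and $\sum_{m=1}^n(m+1)!\leq2(n+1)!$.
\end{proof}

\subsection{Proof of logarithmic embedded resolution}

\begin{proof}[Proof of \textup{(\ref{main})}]
The first paragraph is (\ref{preparation}). As usual, we stop the principalization just before it blows up $X$.

Consider first the ideal of the origin in $\A^c$, with trivial logarithmic structure. By functoriality, all its centers lie over the origin. Its first non-trivial blow-up is of type (A) with $q=0$, because there is no boundary yet. So this is the blow-up of the reduced origin, at some step $(c,\theta_c)$.

Now apply (\ref{princ}) to the pullback of the ideal of $X$ to $Y_0$. Let $\Pi$ consist of the non-trivial blow-ups preceding step $(c,\theta_c)$. This gives (d) and (e). Near $X^{\lsm}$, the ideal of $X$ is generated by $c$ ordinary parameters, so it is a logarithmically smooth pullback of the ideal just considered. Away from $X$ it is pulled back from $\Spec\kk$. Functoriality now gives (b), and shows that over $X^{\lsm}$ the support of the next tube is $X_N$.

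That support is closed, so it contains $X_N$. No component of $X_N$ lies in the boundary, so $q=0$ in the presentation of the tube at each point of $X_N$. There the support is $V(x_1,\dots,x_c)$, which is toroidal, hence normal, of codimension $c$. Thus $X_N$ is a union of its connected components, proving (a).

Finally, $Y_N\to Y$ restricts to an open embedding of $Y_N^\circ$ into $Y^\circ$. So a point of $X_N$ outside the boundary maps to $X^{\lsm}$. This is (c).
\end{proof}

\section{Examples}

\subsection{Logarithmically many blow-ups are necessary}

\begin{proof}[Proof of \textup{(\ref{lower})}]
For $l\geq2$, let $X\subset\A^2$ be the union of the $2^l$ curves
\[
y=c_1x+c_2x^2+\dots+c_lx^l,\qquad c_i\in\{0,1\}.
\]
It has degree at most $l2^l$. We show that $X\times\A^{n-2}$ needs at least $l-1$ blow-ups. Taking the largest $l$ with $l2^l\leq d$ then gives the theorem. Passing to the geometric generic fiber over $\A^{n-2}$, we may assume that $n=2$ and $\kk$ is algebraically closed.

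Let $K$ be the field of Puiseux series in $s$. A \emph{$0$-tree} is a one-element subset of $K$. An \emph{$i$-tree} is a disjoint union of two $(i-1)$-trees $S',S''$ such that all differences $a-b$, with $a\in S'$ and $b\in S''$, have the same leading term. For $i\geq1$ and any $\psi\in K$, the ultrametric inequality shows that on one of the two halves the elements $a-\psi$ have a common non-zero leading term.

An \emph{$i$-cluster} on a blow-up consists of a closed point of an \'etale chart, functions $u,y$ in its complete local ring, and $2^i$ Puiseux arcs of the proper transform centered there. We require that $u=s$ on each arc, that the values of $y$ form an $i$-tree, and that each monomial has the same leading term on all the arcs. We also require one of the following:
\begin{enumerate}
\item[(I)] the ring is $\kk[[u^{1/a},y]]$, with boundary $u=0$;
\item[(II)] the logarithmic structure has rank two, and $u,y$ are independent monomials.
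\end{enumerate}
We claim that an $i$-cluster with $i\geq1$ gives rise to an $(i-1)$-cluster after any weighted toroidal blow-up. This is clear if the center misses the point.

In case (I), an ordinary parameter occurring in the center is a unit times $y-\psi(u^{1/a})$. Replace $y$ by this difference. In either case, keep a half of the arcs on which $y$ has a common non-zero leading term. The blow-up is now toric with respect to $u$ and $y$. By \cite[\S4.4]{Que22}, its charts are toric surfaces whose characters are Laurent monomials in roots of $u$ and $y$. Choose these roots with common leading terms. Then the arcs lift to a common point, at which $u$ vanishes.

If that point has rank two, we are in case (II). Otherwise we are in case (I), with new coordinate $y^\alpha u^\beta-\zeta$, where $\alpha\neq0$ and $\beta$ are rational and $\zeta\in\kk$. Since the values of $y$ share a leading term, this substitution multiplies the leading terms of all differences by the same factor. So it preserves trees, which proves the claim.

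Now consider the first center through the origin. In formal coordinates it is $(u^a)$, or $(u^a,y^b)$ with $a\leq b$. For one value of $c_1$, the $2^{l-1}$ corresponding branches are transversal to $u=0$. Parametrize them by $u=s$. The values of $y$ form an $(l-1)$-tree, since the orders of their differences are the intersection numbers of the branches. These arcs lift to the $u$-chart, where $u$ is a monomial. Keeping one half as above gives an $(l-2)$-cluster.

A toroidal curve contains no point of type (II). At a point of type (I) it is a graph $y=\psi(u^{1/a})$. So it carries no $i$-cluster with $i\geq1$, and at least $l-2$ further blow-ups are needed.
\end{proof}

\subsection{Blowing up the worst singularity is slower}\label{slow}

Let $X_l=V\bigl(\prod_{i=1}^l(y-x^i)\bigr)\subset\A^2$, of degree $d=l(l+1)/2$, with $l\geq2$. At the origin, the reduced center of \cite{Que22} is $(x,y)$, whether the boundary is empty or is $x=0$. The invariant is $(l,l)$ in the first case and $(l,\infty)$ in the second. At the origin of the $x$-chart, the proper transform is $X_{l-1}$, with boundary $x=0$. So that algorithm takes at least $l-1\sim\sqrt{2d}$ steps, whereas (\ref{main}) takes at most $12\log_2(12d)$.

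\begin{thebibliography}{ABQTW25}

\bibitem[ABQTW25]{ABQTW25} D.~Abramovich, A.~Belotto da Silva, M.~H.~Quek, M.~Temkin, and J.~W{\l}odarczyk, \emph{Logarithmic resolution of singularities in characteristic 0 using weighted blow-ups}, arXiv:2503.13341.

\bibitem[ABTW25]{ABTW25} D.~Abramovich, A.~Belotto da Silva, M.~Temkin, and J.~W{\l}odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.

\bibitem[AM93]{AM93} R.~Achilles and M.~Manaresi, \emph{Multiplicity for ideals of maximal analytic spread and intersection theory}, J. Math. Kyoto Univ. \textbf{33} (1993).

\bibitem[AQ24]{AQ24} D.~Abramovich and M.~H.~Quek, \emph{Logarithmic resolution via multi-weighted blow-ups}, \'Epijournal G\'eom. Alg\'ebrique (2024), arXiv:2112.06361.

\bibitem[ATW20a]{ATW20a} D.~Abramovich, M.~Temkin, and J.~W{\l}odarczyk, \emph{Principalization of ideals on toroidal orbifolds}, J. Eur. Math. Soc. \textbf{22} (2020).

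\bibitem[ATW20b]{ATW20b} D.~Abramovich, M.~Temkin, and J.~W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[ATW24]{ATW24} D.~Abramovich, M.~Temkin, and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024), 1557--1587.

\bibitem[BGMW11]{BGMW11} E.~Bierstone, D.~Grigoriev, P.~Milman, and J.~W{\l}odarczyk, \emph{Effective Hironaka resolution and its complexity}, Asian J. Math. \textbf{15} (2011), arXiv:1206.3090.

\bibitem[BGMW25]{BGMW25} E.~Bierstone, D.~Grigoriev, P.~Milman, and J.~W{\l}odarczyk, \emph{Effective resolution of singularities}, arXiv:2511.07639.

\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GG99]{GG99} T.~Gaffney and R.~Gassler, \emph{Segre numbers and hypersurface singularities}, J. Algebraic Geom. \textbf{8} (1999).

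\bibitem[Hal14]{Hal14} I.~Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. Lond. Math. Soc. \textbf{109} (2014).

\bibitem[HS06]{HS06} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem[Kat94]{Kat94} K.~Kato, \emph{Toric singularities}, Amer. J. Math. \textbf{116} (1994), 1073--1099.

\bibitem[KL77]{KL77} T.-C.~Kuo and Y.~C.~Lu, \emph{On analytic function germs of two complex variables}, Topology \textbf{16} (1977).

\bibitem[Kol99]{Kol99} J.~Koll\'ar, \emph{Effective Nullstellensatz for arbitrary ideals}, J. Eur. Math. Soc. \textbf{1} (1999), arXiv:math/9805091.

\bibitem[LO95]{LO95} D.~T.~L\^e and M.~Oka, \emph{On resolution complexity of plane curves}, Kodai Math. J. \textbf{18} (1995).

\bibitem[Niz06]{Niz06} W.~Nizio{\l}, \emph{Toric singularities: log-blow-ups and global resolutions}, J. Algebraic Geom. \textbf{15} (2006), 1--29.

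\bibitem[PP11]{PP11} P.~Popescu-Pampu, \emph{Introduction to Jung's method of resolution of singularities}, Contemp. Math. \textbf{538} (2011), arXiv:math/0703353.

\bibitem[Que22]{Que22} M.~H.~Quek, \emph{Logarithmic resolution via weighted toroidal blow-ups}, Algebr. Geom. \textbf{9} (2022), arXiv:2005.05939.

\bibitem[Tem25]{Tem25} M.~Temkin, \emph{Dream resolution and principalization II: excellent schemes}, arXiv:2507.11698.

\bibitem[Tev14]{Tev14} J.~Tevelev, \emph{On a question of B.~Teissier}, Collect. Math. \textbf{65} (2014).

\bibitem[W{\l}o20]{Wlo20} J.~W{\l}odarczyk, \emph{Functorial resolution except for toroidal locus. Toroidal compactification}, arXiv:2007.13846.

\bibitem[W{\l}o26]{Wlo26} J.~W{\l}odarczyk, \emph{Functorial simple normal crossings resolution of quasi-excellent schemes in characteristic zero}, arXiv:2612.45015.

\end{thebibliography}

\end{document}
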